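\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\zo}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\Deg}{\mathrm{Deg}}
\newcommand{\Horn}{\mathrm{Horn}}
\newcommand{\Step}{\mathrm{Step}}
\newcommand{\sel}{\mathrm{sel}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\cP}{\mathcal{P}}

\title{The complexity of polynomial calculus degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every field, every $d\ge3$, and every $\eps>0$, no deterministic word RAM decides in time $O(N^{d-1-\eps})$ whether a 3CNF with $N$ clauses has a polynomial calculus refutation of degree $d$. The bound is unconditional, and it holds even under the promise that the degree is either at most $d$ or $N^{\Omega(1)}$. Thus the $N^{O(d)}$ Gr\"obner basis algorithm of Clegg, Edmonds, and Impagliazzo is optimal up to a constant factor in the exponent. When $d$ is part of the input, the problem is EXPTIME-complete over every finite field, and the degree is EXPTIME-hard to approximate within $N^{1/2-\eps}$ over every field. The closest earlier result is for exact resolution width (Berkholz, FOCS 2012).

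As an application of the construction, we show that the degree-$d$ algorithm can need $N^{d-1-\eps}$ rounds, nearly matching the upper bound $O(N^{d-1})$. This yields a supercritical size-depth trade-off for polynomial calculus.
\end{abstract}

\section{Introduction and our results}\label{s-intro}

Polynomial calculus refutes a system of polynomial equations in Boolean variables by deriving $1=0$, using linear combinations and multiplication by variables. Clegg, Edmonds, and Impagliazzo \cite{CEI96} introduced it together with a proof search algorithm: if a 3CNF with $N$ clauses has a refutation of degree $d$, then a truncated Gr\"obner basis computation finds one with $N^{O(d)}$ field operations. The computation can be organized in rounds. A round multiplies the known polynomials of degree less than $d$ by every variable and performs Gaussian elimination, which may uncover new polynomials of degree less than $d$. Variants of this procedure are standard in algebraic cryptanalysis, where the least sufficient degree is studied as the solving degree or the last fall degree \cite{HKYY18,CG23}.

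We consider two questions about this algorithm. The first is whether some other method decides much faster if a degree-$d$ refutation exists. For resolution, the analogous question was answered by Berkholz \cite{Ber12}. He shows that resolution width is EXPTIME-complete, and that width $k\ge15$ cannot be decided in time $O(N^{(k-3)/12})$ on multitape Turing machines. A recent preprint \cite{Ope26} proves an $n^{\Omega(k)}$ time bound for $k$-dimensional Weisfeiler--Leman equivalence. Berkholz's reduction distinguishes two consecutive values of the width, and it gives no control over proofs that use linear algebra. For polynomial calculus, finding short proofs is known to be hard under complexity assumptions \cite{GL10,dRGNPRS21}. But to our knowledge the complexity of the degree has remained open, and no unconditional bound excluded time $f(d)\cdot N^2$.

The second question is how many rounds the algorithm needs. Every unsatisfiable 3CNF has a refutation of depth $O(N)$ if degree and size are unrestricted. A trade-off is called \emph{truly supercritical} if restricting one resource pushes another beyond such a worst-case bound, measured in the size of the formula. Trade-offs of this kind for depth were obtained recently for resolution, cutting planes, and monotone circuits \cite{dRFJNP25,GMRS25}. For polynomial calculus they are known for space \cite{BNT13}, but we know of none for depth.

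\subsection{Our results}

We answer both questions, over every field at once.

Fix a field $\F$. We reduce modulo $x^2=x$, so all polynomials are multilinear. A clause is identified with the indicator of its falsifying assignment; for example $x\vee\neg y$ becomes $(1-x)y$. Given a set of polynomials, called axioms, and a bound $d$, let $V_0$ be the span of the axioms of degree at most $d$, and let
\[
V_{r+1}:=V_r+\mathrm{span}\{xf : x\text{ a variable},\ f\in V_r,\ \deg f<d\}.
\]
A polynomial is \emph{derivable in degree $d$} if it lies in some $V_r$. There is a \emph{degree-$d$ refutation in $r$ rounds} if $1\in V_r$. We write $\Deg_\F(\phi)$ for the least degree of a refutation of $\phi$, or $\infty$ if there is none. This is the usual degree measure. An ordinary line-by-line refutation of degree $d$ and depth $r$ shows that $1\in V_r$, so lower bounds on rounds are also lower bounds on depth.

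\begin{theorem}[Fixed degree]\label{t-main}
For every integer $d\ge3$ and every $\eps>0$ there is $\delta>0$ such that no deterministic word RAM running in time $O(N^{d-1-\eps})$ distinguishes, for all large $N$, the following two kinds of 3CNFs $\phi$ with $N$ clauses:
\begin{enumerate}
\item $\Deg_\F(\phi)\le d$ for every field $\F$;
\item $\Deg_\F(\phi)>N^\delta$ for every field $\F$.
\end{enumerate}
\end{theorem}

Already degree $3$ requires nearly quadratic time. Moreover, for any functions $f$ and $g$, time $f(d)\cdot N^{o(d)}$ does not suffice to tell degree at most $d$ from degree more than $g(d)$. The theorem concerns deterministic algorithms, and it leaves a constant factor between the exponents of the lower and upper bounds.

\begin{theorem}[Variable degree]\label{t-exp}
For every field $\F$ and every $\eps>0$ it is EXPTIME-hard, given an unsatisfiable 3CNF $\phi$ with $N$ clauses and an integer $d$, to distinguish $\Deg_\F(\phi)\le d$ from $\Deg_\F(\phi)>d\cdot N^{1/2-\eps}$. For finite $\F$, deciding whether $\Deg_\F(\phi)\le d$ is EXPTIME-complete.
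\end{theorem}

We claim completeness only for finite fields because over $\mathbb{Q}$ the coefficients of a refutation can be very long \cite{Hak21}. For an inconsistent system that includes the equations $x^2=x$, the refutation degree is the last fall degree of \cite{HKYY18}. So computing the last fall degree of a cubic system over $\F_2$ is EXPTIME-hard, although deciding whether the system has a solution is in NP.

\paragraph{Rounds and depth.}
As long as the spaces $V_r$ keep growing, so do their subspaces of polynomials of degree less than $d$. Hence $O(N^{d-1})$ rounds always suffice. We show that this exponent is exact, and that allowing a much larger degree does not help.

\begin{theorem}[Rounds]\label{t-rounds}
For every integer $d\ge3$ and every $\eps>0$ there are $\delta>0$ and 3CNFs with $N$ clauses, for infinitely many $N$, such that the following holds over every field. The formula has a refutation of degree $d$, and every refutation of degree at most $N^\delta$ takes at least $N^{d-1-\eps}$ rounds.
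\end{theorem}

The size of a line-by-line refutation is its total number of monomials. The next lower bound holds even for PCR \cite{ABRW02}, the extension that has a twin variable $\bar x$ and an axiom $x+\bar x-1$ for each variable $x$.

\begin{corollary}[Size versus depth]\label{co-size}
For every integer $c\ge1$ there are $\delta>0$ and 6CNFs with $N$ clauses, for infinitely many $N$, such that the following holds over every field. The formula has a polynomial calculus refutation of size polynomial in $N$, and every PCR refutation of size at most $2^{N^\delta}$ has depth at least $N^c$.
\end{corollary}

\subsection{Techniques}

\paragraph{Background: computation as a Horn formula.}
Deterministic time $T$ can be simulated in alternating space $O(\log T)$ \cite{CKS81}. This gives a Horn formula, with one variable per configuration, that is unsatisfiable exactly when the computation accepts. It then has a refutation of constant degree. But the formula has size at least $T$, so the time hierarchy theorem says nothing about it. We need a formula of size about $T^{1/(d-1)}$ that behaves in the same way for low-degree proofs.

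\paragraph{Slots.}
If the computation rejects, the losing configurations form a set that contains the start configuration and is closed in a suitable sense. Our formula asserts that such a set fits in a small number of \emph{slots}, joined by pointers. The contents of a slot are cut into $k=d-1$ blocks, with one variable for each possible value of each block. A configuration is then a monomial of degree $k$. If the computation accepts, a proof of degree $k+1$ shows by induction that no slot holds a winning configuration.

If the computation rejects, then the closed set exists, but it may be too large for the slots. Razborov \cite{Raz98} proved that low-degree proofs cannot refute the pigeonhole principle, however many pigeons there are. We use this to show that they cannot notice the shortage of slots. Reducing from the pigeonhole principle to a formula that asserts the existence of a small object is an idea from the proofs that automating is NP-hard \cite{AM20,dRGNPRS21}. Here the reduction also preserves the number of rounds up to a constant factor, which gives Theorem \ref{t-rounds}.

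\paragraph{Getting the exponent.}
For the formula to be small, a step from one configuration to the next must act on each block separately. For the exponent to be $d-1$, the tape must have only $(1+o(1))\log T$ bits. Jahanjou, Miles, and Viola \cite{JMV13} meet similar demands for nondeterministic time. They route memory accesses through a network with short labels, and they make the computation of a neighbor's label local by turning each of its steps into a separate node. We use both techniques. Their routing is guessed, however, and ours must be computed while the machine runs. For this we use a version of the online routing by which cyclic circuits simulate RAMs, due to Heath, Kolesnikov, and Ostrovsky \cite{HKO23} and Heath \cite{Hea23}. We give a full construction, since we need its labels to be editable in place.

\paragraph{Organization.}
The simulation of RAMs is in \S\ref{s-ram}. We define the formula and give its refutation in \S\ref{s-slots}, and prove the degree lower bound in \S\ref{s-pigeons}. Theorems \ref{t-main} and \ref{t-exp} follow in \S\ref{s-together}. Theorem \ref{t-rounds} and Corollary \ref{co-size} are proved in \S\ref{s-depth}.

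\section{Editing labels in place}\label{s-ram}

We work with alternating machines that have a large finite control and a short tape.

\begin{definition}
A \emph{program} $\Pi$ on $L$ bits consists of a finite set of states, a list of rules for each state, and a start configuration $v_0$. A \emph{configuration} is a pair $v=(q,\alpha)$ of a state and a tape $\alpha\in\zo^L$. A \emph{rule} is a list of moves, and a \emph{move} is a tuple $e=(i,\beta,\beta',q')$. Moves of different rules are regarded as distinct.

The move $e$ \emph{applies} to $v$ if it belongs to a rule of $q$ and bit $i$ of $\alpha$ is $\beta$. In that case $e(v)$ is obtained by setting this bit to $\beta'$ and the state to $q'$. We require that at most two moves of any one rule apply to any one configuration.

The \emph{winning} configurations form the least set with this property: $v$ is winning if its state has a rule such that $e(v)$ is winning for every move $e$ of the rule that applies to $v$. The program \emph{accepts} if $v_0$ is winning. Its size $|\Pi|$ is the total number of states, rules, and moves.
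\end{definition}

A state with no rules never wins, and a state with an empty rule always wins. The two moves $(1,0,0,q')$ and $(1,1,1,q')$ together form an unconditional \emph{jump} to $q'$. Two jumps in one rule give a conjunction, and jumps in separate rules give a disjunction. A rule whose only move is $(i,1-\beta,1-\beta,q')$, where $q'$ has no rules, tests whether bit $i$ equals $\beta$. One state suffices to flip a bit of the tape, and $L$ states suffice to subtract $1$ modulo $2^L$, one bit per move.

A word RAM with time bound $T$ has words of $O(\log T)$ bits and the usual arithmetic, Boolean, shift, and indirect addressing instructions.

\begin{theorem}\label{t-ram}
Let $M$ be a deterministic word RAM that runs in time $T=T(n)\ge n$. Given $x\in\zo^n$ and $T$, one can construct a program on $\log T+O(\log\log T)$ bits that accepts iff $M$ accepts $x$. The construction time and the size of the program are $O((n\log T)^{c_0})$, where $c_0$ does not depend on $M$.
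\end{theorem}

In the rest of this section, the exponents in polynomial bounds do not depend on $M$. We first arrange that each piece of memory is read at most once.

\begin{lemma}\label{l-once}
In time $(n\log T)^{O(1)}$ one can construct numbers $h=\log T+O(\log\log T)$ and $w=\log^{O(1)}T$ with $w\ge3h$, a string $s_0\in\zo^w$, and a circuit $\Step$, with the following properties. Let $\tau:=2^{h-1}-1$. There are strings $s_1,\ldots,s_\tau\in\zo^w$ such that, writing $a_t$ for the number in the first $h$ bits of $s_t$:
\begin{enumerate}
\item the addresses $a_0,\ldots,a_\tau$ are distinct, and each $a_t$ is either at most $t$ or greater than $\tau$;
\item $s_{t+1}=\Step(s_t,y_t)$ for $t<\tau$, where $y_t:=s_{a_t}$ if $a_t\le\tau$ and $y_t:=0^w$ otherwise;
\item the last bit of $s_\tau$ is the output of $M$ on $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use path copying \cite{ST86}. Represent the memory of $M$ by a binary tree of depth $O(\log T)$ whose leaves hold the memory words. An internal node is a pair of pointers, and a null pointer stands for an all-zero subtree. The string $s_t$ holds the time $t$, the registers and program counter of $M$, a pointer to the root, scratch space for one root-to-leaf path, and a field for one tree node. A node created at time $t$ is placed in that field of $s_t$, and the pointer to it is $t$.

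To load or store a word, walk down from the root and fetch each non-null node of the path into the scratch space. Then create new versions of all nodes of the path, from the bottom up and one per step, keeping the pointers that leave the path. After this the fetched nodes no longer belong to the tree, so no address is fetched twice. A step that needs no fetch uses $a_t=2^{h-1}+t$.

The simulation first stores $x$, which is hardwired in $\Step$, and it idles once $M$ halts. It needs $O(T\log T)$ steps, and we choose $h$ so that $\tau$ is at least this number.
\end{proof}

\paragraph{Routes.}
Think of each $t\le\tau$ as a request that must travel from row $t$ to row $a_t$, where rows are $h$-bit numbers. For $0\le i\le h$, the \emph{$i$-group} of $t$ consists of the requests whose addresses have the same top $i$ bits as $a_t$. It has at most $2^{h-i}$ members. Let $R_i(t)$ be the top $i$ bits of $a_t$, followed by the number of earlier requests in the $i$-group, written with $h-i$ bits. Then $R_i$ is injective, $R_0(t)=t$, and $R_h(t)=a_t$.

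For $i<h$ let $b_i(t)$ be the $(i+1)$st bit of $a_t$ from the top. The \emph{packet} of $t$ is $P_i(t):=(a_t,n_0,n_1)$, where $n_b$ counts the earlier requests $t'$ in the $i$-group with $b_i(t')=b$. The packet determines $R_{i+1}(t)$, which is the top $i+1$ bits of $a_t$ followed by $n_{b_i(t)}$. For $0\le\ell\le h-i$, let $R_{i,\ell}(t)$ be $R_i(t)$ with its $\ell$ lowest bits replaced by those of $R_{i+1}(t)$. Thus $R_{i,0}=R_i$ and $R_{i,h-i}=R_{i+1}$.

Routes do not collide: if $t<t'$ and $b_i(t)=b_i(t')$ then $R_{i,\ell}(t)\ne R_{i,\ell}(t')$. Indeed, equality would put $t$ and $t'$ in the same $i$-group with $R_i(t')-R_i(t)<2^\ell$. They would then be in the same $(i+1)$-group, with
\[
0<R_{i+1}(t')-R_{i+1}(t)\le R_i(t')-R_i(t)<2^\ell .
\]
So the $\ell$ lowest bits would differ, a contradiction.

\paragraph{The network.}
The network has $O(h^2)$ columns, named $S$, $A_i$, $A_i'$ for $0\le i\le h$, and $B_{i,\ell,b}$, $B'_{i,\ell,b}$ for $i<h$, $\ell\le h-i$, $b\in\zo$. Each column has one cell in each row. For every $t\le\tau$ we assign the following \emph{intended contents}, padded to $w$ bits:
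\[
S(t)=s_t,\qquad A_i(R_i(t))=a_t,\qquad B_{i,\ell,b_i(t)}(R_{i,\ell}(t))=P_i(t).
\]
The primed versions of the last two cells are assigned $y_t$. All other cells are intended to be empty. Since routes do not collide, this is well defined.

Cells are filled by the following \emph{updates}. An update fires only if all the cells that it reads are filled.
\begin{enumerate}[(U1)]
\item $S(0)$ gets $s_0$. For $1\le R\le\tau$, $S(R)$ gets $\Step(S(R-1),A_0'(R-1))$.
\item $A_0(R)$ gets the first $h$ bits of $S(R)$.
\item Suppose that $i<h$ and $A_i(R)$ holds an address $a$ whose $(i+1)$st bit is $b$. If the $h-i$ lowest bits of $R$ are zero, then $B_{i,0,b}(R)$ gets $(a,0,0)$. Otherwise, if $B_{i,0,b'}(R-1)$ holds $(a',n_0,n_1)$ for some $b'$, then $B_{i,0,b}(R)$ gets $(a,n_0,n_1)$ with $n_{b'}$ increased by one.
\item For $\ell<h-i$, a packet in $B_{i,\ell,b}(R)$ is copied to $B_{i,\ell+1,b}(R^*)$. Here $R^*$ is $R$ with its $(\ell+1)$st lowest bit set as in the row $R_{i+1}$ that the packet determines.
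\item $A_{i+1}(R)$ gets the address in $B_{i,h-i,b}(R)$, for either $b$.
\item If $A_h(R)$ is filled, then $A_h'(R)$ gets $S(R)$ if $R\le\tau$, and $0^w$ otherwise.
\item If $B_{i,h-i,b}(R)$ is filled, then $B'_{i,h-i,b}(R)$ gets $A'_{i+1}(R)$. If (U4) sends the packet in $B_{i,\ell,b}(R)$ to row $R^*$, then $B'_{i,\ell,b}(R)$ gets $B'_{i,\ell+1,b}(R^*)$. Finally, $A_i'(R)$ gets $B'_{i,0,b}(R)$, for either $b$.
\end{enumerate}

\begin{lemma}\label{l-net}
(a) An update that fires on intended contents writes the intended contents of its target. (b) Starting from the empty network, some sequence of updates fills every cell that has intended contents.
\end{lemma}

\begin{proof}
(a) Updates (U1) and (U2) restate Lemma \ref{l-once}. In (U3) we have $R=R_i(t)$ for some $t$. Either $t$ is first in its $i$-group, or row $R-1$ belongs to the previous request $t'$ of that group, whose packet lies in column $B_{i,0,b_i(t')}$ only. In both cases the update writes $P_i(t)$. Updates (U4) and (U5) follow the route of the unique request that occupies the cell being read. Update (U6) writes $y_t$ at the end of the route of $t$, and (U7) carries it back along that route.

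(b) Use induction on $t$. Suppose that $S(0),\ldots,S(t)$ and the cells of all earlier requests are filled. Then (U2)--(U5) fill the unprimed cells of request $t$. Update (U6) fires because $a_t\le t$ or $a_t>\tau$. Then (U7) fills the primed cells, ending with $A_0'(t)$, and (U1) fills $S(t+1)$ if $t<\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-ram}]
After splitting into cases, there are $O(h^2)$ updates, each of the following form. To fill row $R$ of a given column, it reads at most two cells. These lie in fixed columns, and in row $R$, row $R-1$, or row $R$ with one fixed bit flipped. An And/Or/Not circuit of size $(n\log T)^{O(1)}$ computes, from $R$ and the contents of these cells, a bit saying whether the update fires and the $w$ bits to be written.

The program has $h$ bits of tape, which hold a row. It has a state $[K,j,\beta]$ for each column $K$, position $j\le w$, and bit $\beta$. It also has a state $[U,g,\beta]$ for each update $U$, gate $g$ of its circuit, and bit $\beta$. To \emph{query} whether bit $j$ of a cell read by $U$ equals $\beta$, the program edits the tape into the row of that cell and jumps to $[K,j,\beta]$, where $K$ is the cell's column. This takes $O(h)$ auxiliary states.

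If $g$ is an And gate, then $[U,g,1]$ is the conjunction of the states for its children with value $1$, and $[U,g,0]$ is the disjunction of those with value $0$. Or gates are dual, and Not gates exchange the two values. At an input gate the program tests a bit of the tape or makes a query.

The state $[K,j,\beta]$ is the disjunction, over the updates $U$ that write to column $K$, of the conjunction of three checks:
\begin{itemize}
\item every cell read by $U$ is filled, which is checked by the disjunction of the two queries for its first bit;
\item the gate saying that $U$ fires has value $1$;
\item the $j$th output gate of $U$ has value $\beta$.
\end{itemize}

We claim that $([K,j,\beta],R)$ is winning iff $K(R)$ has intended contents whose $j$th bit is $\beta$. The ``if'' direction follows by induction along the sequence in Lemma \ref{l-net}(b). For the converse, use induction on the stage at which the configuration enters the winning set. The queries used to make it winning were winning earlier, so they are correct. By the first check, all cells read by $U$ have intended contents. By induction on the gates, the other two checks then show that $U$ fires on these contents and writes $\beta$ in position $j$. Now apply Lemma \ref{l-net}(a).

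We take $([S,w,1],\tau)$ as the start configuration.
\end{proof}

\section{Slots}\label{s-slots}

Let $\Pi$ be a program on $k\lambda$ bits and let $m\ge1$. In this section we define a 3CNF $\phi=\phi(\Pi,k,m)$ and show that it has a refutation of degree $k+1$ if $\Pi$ accepts.

Cut a tape $\alpha$ into blocks $\alpha_1,\ldots,\alpha_k\in\zo^\lambda$. A move $e=(i,\beta,\beta',q')$ acts on block $j$ by a partial map $e_j$. If bit $i$ lies outside block $j$, then $e_j$ is the identity. Otherwise $e_j$ is defined on the blocks in which this bit is $\beta$, and it sets the bit to $\beta'$. Each $e_j$ is injective on its domain. A move of state $q$ applies to $(q,\alpha)$ iff all the $e_j(\alpha_j)$ are defined, and then they are the blocks of the new tape.

The slots are $0,1,\ldots,m$. The formula has three kinds of variables.
\begin{itemize}
\item $x[c,q,j,a]$ says that slot $c$ holds a losing configuration with state $q$ whose $j$th block is $a$.
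\item $p[c,e,c']$ says that slot $c$ selects the move $e$, and that the resulting configuration is in slot $c'$.
\item $z[c,G,i]$, for a rule $G$ and $0\le i\le|G|(m+1)$, is the $i$th partial sum of the variables $p[c,e,c']$ with $e\in G$, taken in a fixed order. We write $z[c,G]$ for the last partial sum.
\end{itemize}
Write $v_0=(q_0,\alpha^0)$. In the equations below, $G$ is a rule of state $q$, and $e\in G$ is a move to state $q'$. All indices range over all possible values.
\begin{align}
&1-x[0,q_0,j,\alpha^0_j]=0, \tag{E1}\\
&x[c,q,1,a]\,(1-z[c,G])=0, \tag{E2}\\
&z[c,G,0]=0,\quad z[c,G,i]-z[c,G,i-1]-p[c,e,c']=0
 &&\text{for the $i$th pair }(e,c'), \tag{E3}\\
&p[c,e,c']\,x[c,q,j,a]=0
 &&\text{if $e_j(a)$ is undefined}, \tag{E4}\\
&p[c,e,c']\,\bigl(x[c,q,j,a]-x[c',q',j,e_j(a)]\bigr)=0
 &&\text{if $e_j(a)$ is defined}. \tag{E5}
\end{align}
Each equation has at most three variables. For each equation, and each Boolean assignment to its variables that violates it over the integers, $\phi$ contains the clause that excludes this assignment. So $\phi$ does not depend on the field. By interpolation, each left-hand side is an integer combination of clauses of $\phi$. For (E1) and (E2) it is itself the only clause. The number of clauses is
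\begin{equation}\label{e-size}
N=O(|\Pi|\cdot k\cdot2^\lambda\cdot m^2),
\end{equation}
and $\phi$ can be written down within this time bound, up to logarithmic factors.

\begin{lemma}\label{l-upper}
If $\Pi$ accepts and $k\ge2$, then $\phi$ has a refutation of degree $k+1$ over every field.
\end{lemma}

\begin{proof}
Since $k+1\ge3$, the left-hand sides of (E1)--(E5) are derivable. For a configuration $v=(q,\alpha)$ define the degree-$k$ monomial
\[
X[c,v]:=\prod_{j=1}^k x[c,q,j,\alpha_j].
\]
We show, by induction on the stage at which $v$ becomes winning, that $X[c,v]$ is derivable for every slot $c$. Let $G$ be the rule that makes $v$ winning. We first derive $p[c,e,c']\,X[c,v]$ for all $e\in G$ and all $c'$.

If $e$ does not apply to $v$, this polynomial is an instance of (E4) multiplied by $k-1$ variables. If $e$ applies, then $X[c',e(v)]$ is derivable by induction, and we multiply it by $p[c,e,c']$. Changing one block at a time expresses
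\[
p[c,e,c']\,\bigl(X[c,v]-X[c',e(v)]\bigr)
\]
as a sum of $k$ instances of (E5), each multiplied by $k-1$ variables. Adding the two gives $p[c,e,c']\,X[c,v]$.

Summing (E3) gives the linear polynomial $z[c,G]-\sum_{e\in G,\,c'}p[c,e,c']$. Multiplying it by $X[c,v]$ and using what we just derived gives $z[c,G]\,X[c,v]$. Multiplying (E2), with $a=\alpha_1$, by $k-1$ variables gives $(1-z[c,G])\,X[c,v]$. The sum of these two is $X[c,v]$, and no step exceeded degree $k+1$.

In particular $X[0,v_0]$ is derivable. So is $1-X[0,v_0]$, by telescoping (E1).
\end{proof}

\section{Pigeons}\label{s-pigeons}

We now compare $\phi$ with the uncompressed Horn formula of $\Pi$. The system $\Horn(\Pi)$ has a variable $u_v$ for each configuration $v$, meaning that $v$ is losing. Its axioms are $1-u_{v_0}$ and, for each configuration $v$ and each rule $G$ of its state,
\[
h_{v,G}:=u_v\prod_{e\in G\text{ applies to }v}(1-u_{e(v)}).
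\]
They have degree at most $3$. If $\Pi$ does not accept, then they all vanish when $u_v$ is set to $1$ exactly for the configurations that are not winning. In that case $\Horn(\Pi)$ has no refutation.

\begin{lemma}\label{l-transfer}
Let $D\ge1$ be an integer and $m\ge4D$. If $\phi(\Pi,k,m)$ has a degree-$D$ refutation in $r$ rounds over $\F$, then $\Horn(\Pi)$ has a degree-$3D$ refutation in $3r$ rounds over $\F$. In particular, if $\Pi$ does not accept then $\Deg_\F(\phi)>D$.
\end{lemma}

We use the following result. It is important that the number of pigeons is arbitrary.

\begin{theorem}[\cite{Raz98}]\label{t-raz}
Let $v$ range over any finite set of pigeons and $c$ over $m$ holes. Over every field, the axioms
\[
1-\sum_c\pi[v,c],\qquad \pi[v,c]\,\pi[v',c]\quad(v\ne v'),\qquad \pi[v,c]\,\pi[v,c']\quad(c\ne c')
\]
have no refutation of degree at most $m/2$.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{l-transfer}]
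The pigeons are the configurations other than $v_0$, and the holes are the slots $1,\ldots,m$. A \emph{placement} is a partial injective map from pigeons to holes, extended by putting $v_0$ in slot $0$. We regard $\pi[v,c]$ as the function on placements that indicates whether $v$ is in slot $c$. It is constant if $v=v_0$ or $c=0$. Let $\cP$ be the algebra of $\F$-valued functions on placements, and let $\cP_a$ be the span of the products of at most $a$ of the functions $\pi[v,c]$. Put $g_v:=1-\sum_{c=0}^m\pi[v,c]$, and note that $g_{v_0}=0$.

Let $I\subseteq\cP$ consist of the functions represented by polynomials that are derivable in degree $2D$ from the axioms of Theorem \ref{t-raz}. We claim that
\begin{equation}\label{e-I}
1\notin I,\qquad g_v\in I,\qquad \pi[v,c]\cdot(I\cap\cP_a)\subseteq I\quad\text{for }a<2D.
\end{equation}
The monomials that describe partial injections are linearly independent in $\cP$, as one sees by evaluating a combination at a minimal injection in its support. Every other monomial is a multiple of a quadratic axiom. So a polynomial of degree at most $2D$ that vanishes on all placements is derivable in degree $2D$. Consequently, \emph{every} representative of degree at most $2D$ of a function in $I$ is derivable. This gives the third property, and together with Theorem \ref{t-raz} it gives the first. The second is immediate.

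\paragraph{The substitution.}
Let $U$ be the algebra of multilinear polynomials in the $u_v$. An element of $\cP\otimes U$ is a function of a placement and a Boolean assignment to the $u_v$. If $e\in G$ applies to $v$, define
\[
\sel(v,e):=u_{e(v)}\prod_{e'}(1-u_{e'(v)}),
\]
where $e'$ ranges over the earlier moves of $G$ that apply to $v$. This indicates that $e$ is the first move of $G$ leading to a losing configuration. It has degree at most $2$, and
\[
u_v\Bigl(1-\sum_{e\in G\text{ applies to }v}\sel(v,e)\Bigr)=h_{v,G}.
\]
Now set
\begin{align*}
\rho(x[c,q,j,a])&:=\sum_{v=(q,\alpha):\ \alpha_j=a}\pi[v,c]\,u_v,\\
\rho(p[c,e,c'])&:=\sum_{v:\ e\text{ applies to }v}\pi[v,c]\,\pi[e(v),c']\,u_v\,\sel(v,e),
\end{align*}
and let $\rho(z[c,G,i])$ be the corresponding partial sum. A slot holds at most one configuration, a configuration lies in at most one slot, and at most one move of a rule is selected. So all these sums are $0$ or $1$ at every point, even when evaluated over the integers. Hence $\rho$ extends to an algebra homomorphism from the multilinear polynomials in the variables of $\phi$ to $\cP\otimes U$. The image of a variable has degree at most $2$ in $\pi$ and at most $3$ in $u$.

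Equation (E3) holds at every point by definition. So do (E4) and (E5). To see this, suppose that $\rho(p[c,e,c'])=1$. Then slot $c$ holds some $v=(q,\alpha)$ to which $e$ applies, slot $c'$ holds $e(v)$, and $u_v=u_{e(v)}=1$. Thus $\rho(x[c,q,j,a])=1$ iff $a=\alpha_j$, which gives (E4). Also $\rho(x[c',q',j,e_j(a)])=1$ iff $e_j(a)=e_j(\alpha_j)$, which gives (E5) because $e_j$ is injective. Therefore $\rho$ maps the clauses of (E3)--(E5) to zero.

The clause (E1) is mapped to $1-u_{v_0}$. The clause (E2) is mapped to
\begin{equation}\label{e-E2}
\sum_{v=(q,\alpha):\ \alpha_1=a}\pi[v,c]\Bigl(h_{v,G}+\sum_{e\in G\text{ applies to }v}u_v\,\sel(v,e)\,g_{e(v)}\Bigr).
\end{equation}

\paragraph{Removing the pigeons.}
Let $\Psi$ be the set of linear maps $\psi:\cP\to\F$ that vanish on $I$. Applying $\psi$ to the first factor gives a map $\cP\otimes U\to U$, which we also call $\psi$. Let $W_i$ be the spaces of polynomials derivable from $\phi$ in $i$ rounds of degree $D$, and let $V_i$ be those for $\Horn(\Pi)$ in degree $3D$. We show by induction on $i$ that
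\[
\psi(\rho(f))\in V_{3i}\qquad\text{for all }f\in W_i\text{ and all }\psi\in\Psi.
\]

For $i=0$ it suffices to consider clauses. By \eqref{e-I} we have $\pi[v,c]\,g_{e(v)}\in I$. So $\psi$ maps \eqref{e-E2} to a linear combination of the $h_{v,G}$. It maps $1-u_{v_0}$ to a scalar multiple of itself.

For the inductive step, let $f\in W_i$ have degree less than $D$, and let $y$ be a variable of $\phi$. The polynomial $\rho(f)$ lies in $\cP_{2D-2}\otimes U$ and has degree at most $3D-3$ in $u$. The polynomial $\rho(y)$ is a linear combination of terms $\mu\nu$, where $\mu$ is a product of at most two functions $\pi[v,c]$ and $\nu$ is a monomial of degree at most $3$ in $u$.

Fix one such term. By two applications of \eqref{e-I}, the linear map $g\mapsto\psi(\mu g)$ vanishes on $I\cap\cP_{2D-2}$. Hence it agrees on $\cP_{2D-2}$ with some $\psi'\in\Psi$, and
\[
\psi(\mu\nu\,\rho(f))=\nu\cdot\psi'(\rho(f)).
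\]
By induction $\psi'(\rho(f))\in V_{3i}$, and its degree is at most $3D-3$. Three more rounds multiply it by $\nu$. Summing over the terms gives $\psi(\rho(yf))\in V_{3i+3}$, which completes the induction.

Since $1\notin I$, some $\psi\in\Psi$ has $\psi(1)=1$. So $1\in W_r$ implies $1\in V_{3r}$.
\end{proof}

\begin{remark}\label{r-unsat}
We can make $\phi$ unsatisfiable in all cases by adding $O(m^2)$ clauses. Take $m+1$ new pigeons and a new variable for each pair of a new pigeon and a hole. Introduce Boolean partial sums along every row and column of this array, as in (E3), and require each pigeon's sum to be $1$. Lemma \ref{l-upper} is unaffected. In the proof of Lemma \ref{l-transfer}, add the new pigeons to the old ones and map the new variables to the corresponding $\pi[v,c]$ and their partial sums. The partial-sum equations hold on all placements, and the remaining clauses are mapped to functions $g_v\in I$. So that lemma holds too.
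\end{remark}

\section{Putting it together}\label{s-together}

We use the time hierarchy theorem for RAMs \cite{CR73} in the following form. For every integer $K\ge2$, some language is decided by a deterministic word RAM in time $O(n^K)$ but by none in time $O(n^{K-1})$. (The theorem is proved for logarithmic-cost RAMs. The two models simulate each other with polylogarithmic overhead.)

\begin{proof}[Proof of Theorem \ref{t-main}]
We may assume $\eps\le1$. Let $k:=d-1\ge2$, and let $c_0$ be the constant of Theorem \ref{t-ram}. For an integer $K$, put $\kappa:=K/k+c_0+3$. Since
\[
\kappa(k-\eps)\le K-\eps K/k+k(c_0+3),
\]
we can fix $K$ so large that $\kappa(k-\eps)<K-1$. Let $\delta:=1/\kappa$, and let $M$ decide the language given by the hierarchy theorem for $K$.

On input $x\in\zo^n$, construct the program $\Pi$ of Theorem \ref{t-ram} with $T=O(n^K)$. Pad its tape with fewer than $k$ unused bits, so that its length is $k\lambda$. Then
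\[
2^\lambda\le n^{K/k}\log^{O(1)}n,\qquad |\Pi|\le n^{c_0}\log^{O(1)}n.
\]
Let $\phi:=\phi(\Pi,k,4n)$. By \eqref{e-size}, for large $n$ it has $N\le n^\kappa$ clauses and can be constructed in time $O(n^\kappa)$.

If $M$ accepts $x$, then $\Deg_\F(\phi)\le k+1=d$ for every $\F$, by Lemma \ref{l-upper}. Otherwise $\Deg_\F(\phi)>n\ge N^\delta$ for every $\F$, by Lemma \ref{l-transfer}. An algorithm that distinguishes these cases in time $O(N^{k-\eps})$ would therefore decide the language in time
\[
O\bigl(n^\kappa+n^{\kappa(k-\eps)}\bigr)=O(n^{K-1}),
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-exp}]
We may assume $\eps<1/2$. Fix a language in EXPTIME. Theorem \ref{t-ram} maps an input of length $n$, in polynomial time, to a program $\Pi$ on $L\ge2$ bits with $L,|\Pi|=O(n^b)$, for some constant $b$. Use blocks of one bit, so that $k=L$ and $\lambda=1$. Set $d:=L+1$ and $D:=n^B$, where $B>b/\eps$ is an integer constant.

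Output $\phi(\Pi,L,4D)$ with the extra clauses of Remark \ref{r-unsat}. It is unsatisfiable and has $N=O(n^{2b+2B})$ clauses. If the input is in the language, then the degree is at most $d$. Otherwise it exceeds $D$, and for large $n$
\[
d\cdot N^{1/2-\eps}=O(n^{2b+B-2\eps B})<D.
\]

Over a finite field, the spaces $V_r$ have dimension $2^{O(N)}$ and stabilize after $2^{O(N)}$ rounds. So Gaussian elimination decides the problem in exponential time.
\end{proof}

\section{From degree to depth}\label{s-depth}

Lemma \ref{l-transfer} preserves the number of rounds up to a factor of $3$. So for Theorem \ref{t-rounds} it is enough to find a small program whose Horn formula needs many rounds. We use a pebbling formula on a tall cylinder.

The vertices are the pairs $(t,i)$ with level $0\le t\le H$ and $i\in\mathbb{Z}_W$, where $H\ge1$. There is a variable $y_{t,i}$ for each vertex, and the axioms are
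\begin{equation}\label{e-peb}
1-y_{0,i},\qquad y_{t-1,i}\,y_{t-1,i+1}\,(1-y_{t,i})\quad(t\ge1),\qquad y_{H,0}.
\end{equation}

\begin{lemma}\label{l-peb}
Let $3\le\Delta<W$. Over every field, a degree-$\Delta$ refutation of \eqref{e-peb} takes at least $H/(2\Delta+1)$ rounds.
\end{lemma}

\begin{proof}
For a set $S$ of vertices, let $y_S$ be the product of their variables. Let $\cl(S)$ be the least superset of $S$ that contains $(t,i)$ whenever it contains both $(t-1,i)$ and $(t-1,i+1)$.

We first show that if $|S|<W$ then $\cl(S)$ meets at most $|S|$ levels. Let $n_t$ and $\sigma_t$ be the numbers of vertices of $\cl(S)$ and of $S$ on level $t$. We have $n_0=\sigma_0$ and $n_t\le n_{t-1}+\sigma_t$, so $n_t<W$ for all $t$. A nonempty proper subset of a cycle contains fewer adjacent pairs than elements. Hence $n_t\le n_{t-1}-1+\sigma_t$ whenever $n_{t-1}>0$. Summing over $t$ gives
\[
n_H+|\{t<H:n_t>0\}|\le|S|,
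\]
as required.

For $\ell<H$, write $S\sim_\ell S'$ if $\cl(S)$ and $\cl(S')$ agree on all levels above $\ell$. Call $S$ \emph{dead} if $(H,0)\in\cl(S)$. This depends only on the class of $S$. Let $K_\ell$ be the space of polynomials of degree at most $\Delta$ whose coefficients sum to zero on every $\sim_\ell$-class that is not dead. These spaces increase with $\ell$. None contains $1$, because the empty set is not dead.

The axioms lie in $K_0$. Indeed, $\emptyset\sim_0\{(0,i)\}$, the two monomials of an axiom of the second kind have the same closure, and $\{(H,0)\}$ is dead.

Let $\ell':=\ell+2\Delta+1<H$. We claim that if $f\in K_\ell$ has degree less than $\Delta$, then $y_vf\in K_{\ell'}$ for every vertex $v$. Such an $f$ is a linear combination of monomials $y_S$ with $S$ dead, and of differences $y_S-y_{S'}$ with $S\sim_\ell S'$, where all the sets have size less than $\Delta$. A dead set stays dead when $v$ is added.

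For a difference, the sets $\cl(S\cup\{v\})$ and $\cl(S'\cup\{v\})$ together meet at most $2\Delta$ levels. So both miss some level $t$ with $\ell<t\le\ell'$. Above level $t$, the first set is the closure of the part of $\cl(S)\cup\{v\}$ above level $t$, and likewise for the second. These two parts are equal, since $t>\ell$. Thus $S\cup\{v\}\sim_{\ell'}S'\cup\{v\}$, which proves the claim.

By induction, $V_r\subseteq K_{r(2\Delta+1)}$ as long as $r(2\Delta+1)<H$. For such $r$ we have $1\notin V_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-rounds}]
Let $k:=d-1$, let $\gamma>0$ be a small constant, and let $\lambda$ be large. Set
\[
L:=k\lambda,\qquad H:=2^L-1,\qquad D:=\lceil2^{\gamma\lambda}\rceil,\qquad W:=3D+1.
\]
We define a program $\Pi$ on $L$ bits, whose tape holds a level $t$. Its states are $Q_i$ and $C_{i,j}$, for $i\in\mathbb{Z}_W$ and $1\le j\le L$, and each state has one rule. The rule of $Q_i$ jumps to both $C_{i,1}$ and $C_{i+1,1}$. The rule of $C_{i,j}$ looks at the $j$th lowest bit. If the bit is $1$, it clears it and goes to $Q_i$. If the bit is $0$ and $j<L$, it sets it and goes to $C_{i,j+1}$. In the remaining case no move applies.

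Thus $(C_{i,1},t)$ leads to $(Q_i,t-1)$ if $t\ge1$, and it gets stuck, and so wins, if $t=0$. The start configuration is $(Q_0,H)$. By induction on $t$ every $(Q_i,t)$ is winning, so $\Pi$ accepts. By Lemma \ref{l-upper}, $\phi:=\phi(\Pi,k,4D)$ has a refutation of degree $d$.

Suppose that $\phi$ has a degree-$D$ refutation in $r$ rounds. By Lemma \ref{l-transfer}, $\Horn(\Pi)$ has a degree-$3D$ refutation in $3r$ rounds. Substitute $1-y_{t,i}$ for the variable of $(Q_i,t)$. For a configuration in a state $C_{i,j}$, follow its forced moves, and substitute $1-y_{t,i}$ if they reach $(Q_i,t)$ and $0$ if they get stuck. Every axiom of $\Horn(\Pi)$ becomes zero or an axiom of \eqref{e-peb}. This substitution is affine, so it increases neither the degree nor the number of rounds. Lemma \ref{l-peb} gives
\[
3r\ge\frac{H}{6D+1},
\]
and so $r\ge2^{(k-2\gamma)\lambda}$ for large $\lambda$.

We have $|\Pi|=O(DL)$, so by \eqref{e-size} the formula has $2^\lambda\le N\le2^{(1+4\gamma)\lambda}$ clauses for large $\lambda$. Choose $\gamma$ so that $(k-2\gamma)/(1+4\gamma)\ge k-\eps$, and let $\delta:=\gamma/(1+4\gamma)$. Then $D\ge N^\delta$ and $r\ge N^{k-\eps}$.
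\end{proof}

\begin{proof}[Proof of Corollary \ref{co-size}]
We use the standard combination of Xor substitution and random restriction, cf.~\cite{Ben09}. Let $\phi$ be given by Theorem \ref{t-rounds} with $d=c+2$ and $\eps=1/2$. Write $N_0$ for its number of clauses and $\delta_0$ for the constant of that theorem. Replace each variable $x$ by $x'\oplus x''$, and expand each clause into at most $8$ clauses. This gives a 6CNF $\phi^\oplus$ with $N\le8N_0$ clauses.

Substituting $x'+x''-2x'x''$ for $x$ turns each clause of $\phi$ into a sum of clauses of $\phi^\oplus$. It therefore turns a degree-$d$ refutation of $\phi$ into a degree-$2d$ refutation of $\phi^\oplus$. Keeping only a basis of the derivable polynomials gives size $N^{O(d)}$, as in \cite{CEI96}.

Now let $D:=\lfloor N_0^{\delta_0}\rfloor$, and consider a PCR refutation of $\phi^\oplus$ of size less than $(4/3)^D$. Independently for each pair $x',x''$, pick one of the two variables at random and fix it to a random bit. A monomial that involves at least $D$ pairs survives with probability at most $(3/4)^D$. So some restriction kills all such monomials.

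Apply this restriction, replace every twin $\bar y$ by $1-y$, and reduce to multilinear form. Rename the free variable of each pair as $x$ or $1-x$, so that the Xor of the pair equals $x$. Every axiom becomes zero or a clause of $\phi$, and every line has degree less than $D$. Each inference costs at most one round. By Theorem \ref{t-rounds} the depth is at least $N_0^{c+1/2}\ge N^c$ for large $N$. Finally, with $\delta:=\delta_0/2$ we have $2^{N^\delta}<(4/3)^D$ for large $N$.
\end{proof}

\end{document}
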